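\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Maurey's extension theorem.\\
The Failure of the Converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{fact}{Fact}
\renewcommand{\thefact}{\Roman{fact}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\pend}{\hfill$\Box$\bigskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\mathrm{tr}\,}

\begin{document}

\maketitle

This note is concerned with the Banach spaces $X$ having the {\em Maurey
extension property}: every operator from a subspace of $X$ into a Hilbert
space is the restriction of an operator defined on all of $X$.

In 1974 Maurey [Mau] proved that spaces of type 2 have this property. Whether
the converse holds has been an open problem since then (see [M-P], [C-N]).
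Milman and Pisier [M-P] showed that the property implies weak type 2, and hence
type $p$ for every $p<2$. Weak type 2 is not sufficient, as the twisted Hilbert
space of Su\'arez de la Fuente [Su] shows. Casazza and Nielsen [C-N] obtained
type 2 for Banach lattices, and more generally for spaces with the
Gordon--Lewis property, under the stronger assumption that operators into all
spaces of cotype 2 extend. We show that for operators into Hilbert space the
converse is false. It fails even for spaces with a $1$--unconditional basis, and
even if the extension is required to almost preserve the norm (Section 3).

The same construction gives the order of the constant in the complemented
subspace theorem of Lindenstrauss and Tzafriri [L-T.1]. If all
finite--dimensional subspaces of an infinite--dimensional space are
$\lambda$--complemented, then its distance to a Hilbert space is at most
$C\lambda^2$ [K-M]. Kalton [Ka] determined the behaviour of this distance as
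$\lambda\to1$. For large $\lambda$ the usual examples give only linear growth
and, as far as we know, the true order was unknown. In Section 4 we prove that
it is $\lambda^2$.

Our construction has a parallel in work of Mankiewicz and Szarek [M-S]. They showed that
the pathology of a generic quotient of $l_1^N$ has a threshold, below which one
finds well complemented copies of $l_2^k$ or $l_1^k$. They also analysed
operators one scale of Gelfand numbers at a time, replacing the norm by a
Euclidean one on that scale. In [M-S] the threshold is a limitation, while here
a similar threshold is the tool. We add up spaces, each of which has its threshold far above the
dimensions of the preceding ones. A nuclear operator then splits into a
Euclidean part and parts living in different summands on different scales, and
the losses in the summands do not accumulate. Our spaces are not random. Sums of
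spaces that are ever closer to being Euclidean go back to Johnson [J] (see also
[J-S]), and the iteration resembles the structure of the convexified Tsirelson
space (cf.\ [Pi]).

All spaces are real, and unexplained notions can be found in [L-T.2] and [TJ].
The letters $E,H,Z$ denote Hilbert spaces, finite--dimensional unless stated
otherwise, and $|\cdot|$ denotes their norms. We write $d(X)$ for the
Banach--Mazur distance from $X$ to a Hilbert space. The nuclear norm $\nu(T)$ of
an operator between finite--dimensional spaces is the minimum of
$\sum\|f_j\|\,\|x_j\|$ over the representations $T=\sum f_j\otimes x_j$. Between
Hilbert spaces it is the trace class norm. If the domain or the target is a
Hilbert space, then $\nu(T)\le\|T\|\,\mathrm{rank}\,T$.

\section{Nearly Euclidean spaces. The splitting property}

Let $\kappa(X)$ be the least constant $\kappa$ such that
$$
\|x+y\|^2+\|x-y\|^2\le 2\kappa^2(\|x\|^2+\|y\|^2)\qquad\mbox{for all }x,y\in X .
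$$
Its square is the von Neumann--Jordan constant of $X$.

\begin{lemma}\label{NJ}
If $1\le p\le2$ and $X=(X_1\oplus\dots\oplus X_L)_p$, then
$\kappa(X)\le 2^{2/p-1}\max_k\kappa(X_k)$.
\end{lemma}

\noindent{\bf Proof}\ \ The number $\sqrt2\,\kappa(X)$ is the norm of the map
$(x,y)\mapsto(x+y,x-y)$ on $l_2^2(X)$. The space $l_p^2(X)$ is the $l_p$--sum of
the spaces $l_p^2(X_k)$. Each of the two passages between $l_2^2$ and $l_p^2$
costs a factor $2^{1/p-1/2}$. \pend

Let $X$ be finite--dimensional and let $0<\eta\le1$. An {\em $\eta$--splitting}
of $X$ is a pair of operators $Q:X\to E$, $J:E\to X$ with $QJ=\Id_E$, such that
the projection $R=\Id_X-JQ$ satisfies
\begin{equation}\label{split}
(1+\eta)^{-1}\|x\|\le\left(|Qx|^2+\|Rx\|^2\right)^{1/2}\le(1+\eta)\|x\|
\qquad\mbox{for } x\in X .
\end{equation}
In particular, the norms of $Q$, $J$ and $R$ are at most $1+\eta$. The first
step is to show that, if $\kappa(X)$ is close to $1$, then everything of small
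dimension can be split off in this way.

\begin{lemma}\label{vectors}
For every $s$ and $\eta$ there is $\delta>0$ with the following property. If $X$
is finite--dimensional, $\kappa(X)\le1+\delta$, $y_1,\dots,y_s\in B_X$ and
$f_1,\dots,f_s\in B_{X^*}$, then $X$ has an $\eta$--splitting with
$\|Ry_i\|\le\eta$ and $\|R^*f_i\|\le\eta$ for all $i\le s$.
\end{lemma}

\noindent{\bf Proof}\ \ Otherwise there are counterexamples
$(X_n,y_i^n,f_i^n)$ with $\kappa(X_n)\to1$. The ultraproduct $\mathcal H$ of the
$X_n$ along a free ultrafilter satisfies the parallelogram law, so it is a
Hilbert space. Let $F\subset\mathcal H$ be spanned by the vectors $(y_i^n)_n$
and by the vectors representing the functionals $(f_i^n)_n$, and let
$e_1,\dots,e_r$ be an orthonormal basis of $F$. Represent $e_i$ by unit vectors
$e_i^n\in X_n$, and let $\phi_i^n$ be a norming functional of $e_i^n$. Then
$(\phi_i^n)_n$ is a norming functional of $e_i$, so it equals
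$\langle\cdot,e_i\rangle$.

Define $Q_n:X_n\to l_2^r$ by $Q_nx=(\phi_i^n(x))_i$, and let $J_n:l_2^r\to X_n$
send the unit vectors to $e_1^n,\dots,e_r^n$. Along the ultrafilter
$Q_nJ_n\to\Id$. Replacing $J_n$ by $J_n(Q_nJ_n)^{-1}$, we may assume that
$Q_nJ_n=\Id$ for a set of $n$ in the ultrafilter. The operators
$R_n=\Id-J_nQ_n$ induce on $\mathcal H$ the orthogonal projection onto
$F^\perp$. Therefore $R_ny_i^n\to0$ and, for every bounded sequence
$x_n\in X_n$,
$$
|Q_nx_n|^2+\|R_nx_n\|^2-\|x_n\|^2\to0\qquad\mbox{and}\qquad f_i^n(R_nx_n)\to0 .
$$
Since $(x_n)$ is arbitrary, these limits are uniform on the unit balls. Thus
$(Q_n,J_n)$ is a splitting as required for some $n$, a contradiction. \pend

We say that $X$ has {\em property $S(\eta)$} if the following holds. Whenever
$V_1,V_2$ are operators into $X$ and $W_1,W_2$ are operators defined on $X$, all
of nuclear norm at most $1$, there is an $\eta$--splitting of $X$ with
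$$
\|RV_i\|\le\eta\qquad\mbox{and}\qquad\|W_iR\|\le\eta\qquad(i=1,2).
$$
The domains of the $V_i$ and the targets of the $W_i$ are arbitrary
finite--dimensional normed spaces.

\begin{lemma}\label{operators}
For every $D\ge1$ and $\eta$ there is $\delta>0$ such that every
finite--dimensional space with $d(X)\le D$ and $\kappa(X)\le1+\delta$ has
property $S(\eta)$.
\end{lemma}

\noindent{\bf Proof}\ \ Fix a Euclidean norm with $\|x\|\le|x|\le D\|x\|$ and an
integer $s\ge16D^2/\eta^2$. Let $V=\sum c_j\,g_j\otimes x_j$, where $c_j\ge0$,
$\sum c_j\le1$ and $\|g_j\|,\|x_j\|\le1$. The positive operator
$G=\sum c_j\langle\cdot,x_j\rangle x_j$ has trace at most $D^2$. Let
$y_1,\dots,y_s$ be orthonormal eigenvectors belonging to its $s$ largest
eigenvalues (a full basis if $\dim X<s$), and let $P$ be the orthogonal
projection onto their span. If $|h|=1$ and $Ph=0$, then by the Cauchy--Schwarz
inequality
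$$
|\langle Vy,h\rangle|\le\|y\|\,\langle Gh,h\rangle^{1/2}\le Ds^{-1/2}\|y\| .
$$
Hence $\|(\Id-P)V\|\le\eta/4$. Since $|\langle Vy,y_i\rangle|\le D\|y\|$, every
operator $R$ on $X$ with $\|R\|\le2$ satisfies
$$
\|RV\|\le\frac\eta2+D\sum_{i\le s}\|Ry_i\| .
$$
Apply this to $V_1,V_2$ and, in $X^*$, to $W_1^*,W_2^*$. We obtain at most $2s$
vectors in $B_X$ and at most $2s$ functionals in $B_{X^*}$. It remains to use
Lemma \ref{vectors} with $2s$ and $\eta/(2Ds)$ in place of $s$ and $\eta$. \pend

\section{Lacunary sums.}

Fix $\beta>1$. We shall consider sums $X=(X_1\oplus\dots\oplus X_L)_p$ with
$p\le2$ and $L^{1/p-1/2}\le\beta$. Denote by $\pi_k:X\to X_k$ and
$\iota_k:X_k\to X$ the coordinate maps. By H\"older's inequality,
\begin{equation}\label{holder}
\Big(\sum_k\|\pi_kx\|^2\Big)^{1/2}\le\|x\|\le
\beta\Big(\sum_k\|\pi_kx\|^2\Big)^{1/2}\qquad\mbox{for } x\in X .
\end{equation}
Let the class $\C_0$ consist of the space $\R$. Let $\C_{m+1}$ consist of all
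sums $(X_1\oplus\dots\oplus X_L)_p$ with $X_k\in\C_m$, $3/2\le p<2$ and
$L^{1/p-1/2}=\beta$. The last condition determines $p$ for every large $L$, and
$p\to2$ as $L\to\infty$.

\begin{lemma}\label{classes}
Let $X\in\C_m$. Then

{\rm (i)} the coordinate basis of $X$ is normalized and $1$--unconditional, and
$X$ is $2$--concave and $3/2$--convex with constants $1$,

{\rm (ii)} both $d(X)$ and the type $2$ constant of $X$ are equal to $\beta^m$.
\end{lemma}

\noindent{\bf Proof}\ \ Part (i) follows by induction from Minkowski's
inequality. By (\ref{holder}) and induction, $|x|\le\|x\|\le\beta^m|x|$, where
$|\cdot|$ is the Euclidean norm of the coordinates. Moreover, the right hand
inequality is an equality for some $x\ne0$: take such vectors, of equal length,
in all the summands. For this $x=\sum t_ie_i$ and every choice of signs,
$$
\Big\|\sum\pm t_ie_i\Big\|=\beta^m\Big(\sum\|t_ie_i\|^2\Big)^{1/2}.
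$$
So the type 2 constant is at least $\beta^m$. It is also at most
$d(X)\le\beta^m$. \pend

Now let $0<\eps<1$, and let $X_1,X_2,\dots$ be a finite or infinite sequence of
spaces of finite dimensions $N_1,N_2,\dots$. Put $\eps_k=2^{-k}\eps$, $n_0=0$
and
$$
r_k=\left\lceil\frac{n_{k-1}+N_k}{\eps_k}\right\rceil,\qquad
n_k=n_{k-1}+N_k+r_k,\qquad \eta_k=\frac{\eps_k}{n_{k-1}+1}.
$$
Observe that
\begin{equation}\label{sum}
\eta_k\le\eps\qquad\mbox{and}\qquad\sum_kn_{k-1}\eta_k\le\eps .
\end{equation}
We call the sequence {\em $\eps$--lacunary} if $X_k$ has property $S(\eta_k)$
for every $k$. The number $\eta_k$ depends only on the spaces preceding $X_k$.
Hence, by Lemmas \ref{operators} and \ref{classes}, an $\eps$--lacunary sequence
can be built term by term from prescribed classes $\C_m$. It suffices to take,
at each step, $\kappa(X_k)$ close enough to $1$.

\section{The extension property.}

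\begin{thm}\label{main}
For every $\gamma>1$ there is a reflexive Banach space $X$ with a
$1$--unconditional basis such that

{\rm (i)} $X$ has cotype $2$ but does not have type $2$,

{\rm (ii)} every operator $T$ from a subspace of $X$ into an arbitrary Hilbert
space has an extension $\tilde T$ to $X$ with $\|\tilde T\|\le\gamma\|T\|$.
\end{thm}

\noindent{\bf Remark.} The dual of our space is $2$--convex and $3$--concave,
so it has type 2. Thus a space and its dual may both have the Maurey extension
property without being isomorphic to a Hilbert space. By the result of [C-N]
quoted above, (ii) does not hold, with any constant, for operators into all
spaces of cotype 2. We do not decide whether that stronger property implies type
2 for general Banach spaces.

\medskip
The proof is by induction on $m$, for a dual form of (ii) in which an additional
Hilbert space is carried along. For operators $V:Z\to X$ and $A:Z\to H$, let
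$(V,A)$ be the operator $z\mapsto(Vz,Az)$ from $Z$ into $X\oplus_2H$. For a
finite--dimensional $X$, let $\theta(X)$ be the least $\theta\ge1$ such that,
for all $Z,H,V,A$, there is an orthonormal basis $(z_i)$ of $Z$ with
\begin{equation}\label{theta}
\sum_i\left(\|Vz_i\|^2+\beta^2|Az_i|^2\right)^{1/2}\le\beta\,\theta\,\nu(V,A).
\end{equation}
If $X$ is Euclidean, a basis of singular vectors of $(V,A)$ shows that
$\theta(X)=1$. The point of the next statement is that no factor $\beta$ is lost
in passing from the summands to the sum.

\begin{prop}\label{step}
Let $X_1,\dots,X_L$ be an $\eps$--lacunary sequence with
$\theta(X_k)\le\theta$ for all $k$. Let $X=(X_1\oplus\dots\oplus X_L)_p$, where
$1\le p\le2$ and $L^{1/p-1/2}\le\beta$. Then
$$
\theta(X)\le2^{1/p-1/2}(1+\eps)(1+3\eps)\,\theta+\eps .
$$
\end{prop}

\noindent{\bf Proof of Theorem \ref{main}}\ \ Take $\beta=\sqrt\gamma$.

\medskip
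{\bf Claim}. For every $m$ and $\delta>0$ there is a space in $\C_m$ for which
both $\kappa$ and $\theta$ are at most $1+\delta$.

\medskip
For $m=0$ this is clear. Assume it for $m$. Take $L$ large, and take $\eps$ and
$\delta'$ small. Choose, term by term, an $\eps$--lacunary sequence
$X_1,\dots,X_L$ in $\C_m$ with $\kappa(X_k),\theta(X_k)\le1+\delta'$. Its
$l_p$--sum, where $L^{1/p-1/2}=\beta$, belongs to $\C_{m+1}$. The bounds given
by Lemma \ref{NJ} and Proposition \ref{step} tend to $1$ as $L\to\infty$ and
$\eps,\delta'\to0$, which proves the Claim.

\medskip
Now fix $\eps$ with $(1+\eps)^2(1+3\eps)+\eps\le\beta$. By the Claim, there is an
infinite $\eps$--lacunary sequence with $X_k\in\C_k$ and
$\theta(X_k)\le1+\eps$. Set
$$
X=(X_1\oplus X_2\oplus\cdots)_2 .
$$
This space is reflexive and has a $1$--unconditional basis. By Lemma
\ref{classes}, it is $2$--concave, hence of cotype 2, and it does not have
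type~2. By Proposition \ref{step} with $p=2$,
\begin{equation}\label{trunc}
\theta\big((X_1\oplus\dots\oplus X_L)_2\big)\le\beta\qquad\mbox{for every }L .
\end{equation}

Let $H$ be a Hilbert space of any dimension. Consider a tensor
$V=\sum_jh_j\otimes x_j$ in $H\otimes X$, viewed as an operator from $H$ to $X$,
and let $Z$ be the span of the $h_j$. There is an orthonormal basis $(z_i)$ of
$Z$ with
\begin{equation}\label{basis}
\sum_i\|Vz_i\|\le\gamma\sum_j|h_j|\,\|x_j\| .
\end{equation}
Indeed, for finitely supported $x_j$ this is (\ref{trunc}), used with $A=0$. The
general case follows by approximation, because the set of orthonormal bases of
$Z$ is compact.

Let $Y$ be a subspace of $X$ and let $T:Y\to H$. If $V$ takes its values in $Y$,
then (\ref{basis}) gives
$$
|\tr TV|=\Big|\sum_i\langle TVz_i,z_i\rangle\Big|\le
\gamma\|T\|\sum_j|h_j|\,\|x_j\| .
$$
This holds for every representation of $V$ in $H\otimes X$. So the functional
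$V\mapsto\tr TV$ on $H\otimes Y$ has norm at most $\gamma\|T\|$ with respect to
the projective norm of $H\otimes X$. A Hahn--Banach extension of it is given by
an operator $\tilde T:X\to H$ of norm at most $\gamma\|T\|$. Since
$\langle\tilde Ty,h\rangle=\langle Ty,h\rangle$ for all $y\in Y$ and $h\in H$,
this operator extends $T$. \pend

\noindent{\bf Proof of Proposition \ref{step}}\ \ We may assume that
$\nu(V,A)=1$. Write
$$
(V,A)=\sum_jg_j\otimes(x_j,h_j),\qquad g_j\in Z,\qquad
\sum_j|g_j|\,\|(x_j,h_j)\|=1 ,
$$
and put $V_k=\pi_kV$. Since $\nu(V_k)\le1$, there is an $\eta_k$--splitting
$Q_k:X_k\to E_k$, $J_k:E_k\to X_k$ with
\begin{equation}\label{small}
\|R_kV_k\|\le\eta_k .
\end{equation}
We add all the Euclidean parts to $A$. That is, we put
$H'=(H\oplus E_1\oplus\dots\oplus E_L)_2$ and define $A':Z\to H'$ by
$$
A'z=(Az,Q_1V_1z,\dots,Q_LV_Lz).
$$
Then $A'=\sum g_j\otimes h_j'$, where $h_j'=(h_j,Q_1\pi_1x_j,\dots,Q_L\pi_Lx_j)$.
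By (\ref{split}) and the left hand inequality in (\ref{holder}),
\begin{equation}\label{pyth}
\sum_k\|R_k\pi_kx_j\|^2+|h_j'|^2\le(1+\eps)^2\|(x_j,h_j)\|^2 .
\end{equation}
In particular, $\nu(A')\le2$.

Next we divide $Z$ into scales. Fix an orthonormal basis of $Z$ consisting of
singular vectors of $A'$, in decreasing order of the singular values. Let $F_k$
be the span of its first $r_k$ elements ($F_k=Z$ if $\dim Z<r_k$). Then
\begin{equation}\label{sing}
\|A'|_{F_k^\perp}\|\le2/r_k\qquad\mbox{and}\qquad A'(F_k^\perp)\perp A'(F_k).
\end{equation}
Put $Z_0=\{0\}$ and
$$
Z_k=Z_{k-1}+(\ker R_kV_k)^\perp+F_k,\qquad H_k=A'(Z_k)\qquad(1\le k\le L).
$$
Thus $\dim Z_k\le n_k$. Put also $H_0=\{0\}$, $Z_{L+1}=Z$ and $H_{L+1}=H'$. For
$k\le L+1$, let $\Pi_k$ and $\Pi_k'$ be the orthogonal projections onto
$Z_k\ominus Z_{k-1}$ and $H_k\ominus H_{k-1}$, respectively. We agree that
$X_{L+1}=\{0\}$, so that all operators into it vanish.

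\medskip
{\bf Claim}. $\displaystyle\sum_{k=1}^{L+1}\nu\big((R_kV_k,A')\Pi_k\big)\le1+3\eps$.

\medskip
We have $A'\Pi_k=\Pi_k'A'\Pi_k+P_{H_{k-1}}A'\Pi_k$, where $P_{H_{k-1}}$ is the
orthogonal projection onto $H_{k-1}$. The last term vanishes for $k=1$. For
$k\ge2$ the range of $\Pi_k$ lies in $F_{k-1}^\perp$. So, by (\ref{sing}), this
term has norm at most $2/r_{k-1}$ and takes its values in
$H_{k-1}\ominus A'(F_{k-1})$. The latter space has dimension at most
$n_{k-2}+N_{k-1}$. Hence the nuclear norm of the term is at most $2\eps_{k-1}$,
and all such terms together contribute at most $2\eps$. On the other hand,
$$
(R_kV_k,\Pi_k'A')\Pi_k=\sum_j\Pi_kg_j\otimes(R_k\pi_kx_j,\Pi_k'h_j').
$$
For each $j$, the Cauchy--Schwarz inequality and (\ref{pyth}) give
$$
\sum_k|\Pi_kg_j|\left(\|R_k\pi_kx_j\|^2+|\Pi_k'h_j'|^2\right)^{1/2}
\le(1+\eps)\,|g_j|\,\|(x_j,h_j)\| .
$$
Summation over $j$ proves the Claim.

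\medskip
For each $k\le L+1$ apply (\ref{theta}), in the space $X_k$, to the restrictions
of $R_kV_k$ and $A'$ to $\Pi_kZ$. By the Claim, we obtain orthonormal bases
$\mathcal B_k$ of $\Pi_kZ$ with
\begin{equation}\label{bases}
\sum_k\sum_{z\in\mathcal B_k}\left(\|R_kV_kz\|^2+\beta^2|A'z|^2\right)^{1/2}
\le\beta\,\theta\,(1+3\eps).
\end{equation}
Their union is an orthonormal basis of $Z$, and we check (\ref{theta}) for it.

Let $z\in\mathcal B_k$. Since $z\perp Z_{k-1}$, we have $R_lV_lz=0$ for $l<k$.
Therefore $Vz=y+y'$, where
$$
\pi_ky=V_kz,\qquad\pi_ly=J_lQ_lV_lz\quad(l\ne k),\qquad
y'=\sum_{l>k}\iota_lR_lV_lz .
$$
We separate the $k$th coordinate of $y$ and apply the right hand inequality in
(\ref{holder}) only to the remaining ones. Together with (\ref{split}), this
yields
\begin{eqnarray*}
\|y\|^2&\le&2^{2/p-1}\Big(\|\pi_ky\|^2+\beta^2\sum_{l\ne k}\|\pi_ly\|^2\Big)\\
&\le&2^{2/p-1}(1+\eps)^2\Big(\|R_kV_kz\|^2+\beta^2\sum_{l}|Q_lV_lz|^2\Big).
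\end{eqnarray*}
Consequently, by (\ref{small}),
$$
\left(\|Vz\|^2+\beta^2|Az|^2\right)^{1/2}\le2^{1/p-1/2}(1+\eps)
\left(\|R_kV_kz\|^2+\beta^2|A'z|^2\right)^{1/2}+\sum_{l>k}\eta_l .
$$
Now sum over all the basis vectors. A given $\eta_l$ occurs $\dim Z_{l-1}\le
n_{l-1}$ times, so by (\ref{sum}) the last terms contribute at most $\eps$. The
Proposition follows from (\ref{bases}). \pend

\section{The complemented subspaces.}

For $\lambda\ge1$, let $f(\lambda)$ be the supremum of $d(X)$ over all
infinite--dimensional Banach spaces $X$ in which every finite--dimensional
subspace is the range of a projection of norm at most $\lambda$. The following
form of the Lindenstrauss--Tzafriri theorem is due to Kadets and Mityagin [K-M]
(see also [A-K], Section 12.4).

\begin{fact}\label{KM}
There is a numerical constant $C$ such that $f(\lambda)\le C\lambda^2$ for all
$\lambda\ge1$.
\end{fact}

\begin{thm}\label{LT}
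For every $m\ge0$ there is a finite--dimensional space $X$ with $d(X)=4^m$ such
that every closed subspace of $X\oplus_2l_2$ is the range of a projection of
norm at most $40\cdot2^m$.
\end{thm}

\begin{cor}\label{order}
For all $\lambda\ge1$ we have $\lambda^2/6400\le f(\lambda)\le C\lambda^2$.
\end{cor}

\noindent{\bf Remark.} The spaces $X$ themselves show that the exponent cannot
be smaller than $2$ in the finite--dimensional versions of the theorem either
(for these, see [F-L-M] and [Ka]).

\medskip
From now on $\beta=4$. We put $a_m=32\cdot2^m$ and $b_m=4\cdot2^m-3$. If $q$ is
a Euclidean norm on $X$, then $\nu_q$ denotes the trace class norm of operators
on $(X,q)\oplus_2Z$.

\begin{prop}\label{similar}
For every $m$ and $\delta>0$ there is $X\in\C_m$ with $\kappa(X)\le1+\delta$ and
with the following property. For all operators $u:X\to X$, $v:Z\to X$ and
$w:X\to Z$ there is a Euclidean norm $q$ on $X$ such that
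$4^{-m}\|\cdot\|\le q\le4^m\|\cdot\|$ and
$$
\nu_q\begin{pmatrix}u&v\\ w&0\end{pmatrix}\le
a_m\,\nu(u)+b_m\big(\nu(v)+\nu(w)\big).
$$
\end{prop}

\noindent{\bf Proof of Corollary \ref{order}}\ \ The upper bound is Fact
\ref{KM}. For $\lambda<40$ the lower bound is trivial. Otherwise apply Theorem
\ref{LT} with $40\cdot2^m\le\lambda<80\cdot2^m$. \pend

\noindent{\bf Proof of Theorem \ref{LT}}\ \ Let $X$ be given by Proposition
\ref{similar}. By Lemma \ref{classes}, $d(X)=4^m$. Consider first a subspace $F$
of $X\oplus_2Z$, with $Z$ finite--dimensional. The projections onto $F$ form a
translate of the space of operators which vanish on $F$ and take values in $F$.
Under trace duality, the annihilator of this space consists of the operators
leaving $F$ invariant. Hence the least norm of a projection onto $F$ equals
$$
\max\{\tr(T|_F)\,:\,T(F)\subset F,\ \nu(T)\le1\}.
$$
Each of the four blocks of such a $T$ has nuclear norm at most $1$. So, for a
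suitable $q$,
$$
\tr(T|_F)\le\nu_q(T)\le a_m+2b_m+1\le40\cdot2^m .
$$
Every finite--dimensional subspace of $X\oplus_2l_2$ is contained in some
$X\oplus_2Z$, and the latter is $1$--complemented. Finally, a closed subspace
$F$ is the closure of an increasing union of finite--dimensional ones. By
reflexivity, the corresponding projections have a cluster point in the weak
operator topology, and it is a projection onto $F$. \pend

\noindent{\bf Proof of Proposition \ref{similar}}\ \ For $m=0$ take $X=\R$ and
$q=|\cdot|$. Assume the statement for $m$. Choose an $\eps$--lacunary sequence
$X_1,\dots,X_L$ of spaces satisfying it, and let $X\in\C_{m+1}$ be its
$l_p$--sum. By Lemma \ref{NJ}, we can have $\kappa(X)\le1+\delta$ by taking $L$
large and all the $\kappa(X_k)$ close to $1$. We shall show that $X$ has the
required property if $\eps$ is small. Below, $O(\eps)$ denotes a quantity
bounded by $\eps$ times a constant depending only on $m$.

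Let $T=\left(\begin{smallmatrix}u&v\\ w&0\end{smallmatrix}\right)$ and assume, as
we may, that $\nu(u)+\nu(v)+\nu(w)=1$. Apply property $S(\eta_k)$ to the
operators $\pi_ku$, $\pi_kv$, $u\iota_k$ and $w\iota_k$. We get splittings
$(Q_k,J_k)$ such that $\rho_k=R_k\pi_k$ and $\sigma_k=\iota_kR_k$ satisfy
\begin{equation}\label{four}
\|\rho_ku\|,\ \|\rho_kv\|,\ \|u\sigma_k\|,\ \|w\sigma_k\|\le\eta_k .
\end{equation}
Let $E=(E_1\oplus\dots\oplus E_L)_2$, and let $Q:X\to E$ and $J:E\to X$ be the
direct sums of the $Q_k$ and of the $J_k$. Then
$$
\Id_X=JQ+\sum_k\sigma_k\rho_k,\qquad\|Q\|\le1+\eps,\qquad\|J\|\le4(1+\eps).
$$
Put $Z'=E\oplus_2Z$. Define $V:Z'\to X$, $W:X\to Z'$ and $T_0:Z'\to Z'$ by
$$
V(e,z)=uJe+2vz,\qquad Wx=\big(Qux,\tfrac12wx\big),
$$
$$
T_0(e,z)=\big(QuJe+2Qvz,\tfrac12wJe\big).
$$
Up to terms $O(\eps)$, their nuclear norms are bounded, respectively, by
\begin{equation}\label{three}
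4\nu(u)+2\nu(v),\qquad\nu(u)+\tfrac12\nu(w),\qquad4\nu(u)+2\nu(v)+2\nu(w).
\end{equation}

{\bf Claim}. Up to terms $O(\eps)$,
$$
\sum_k\nu(\rho_ku\sigma_k)\le\nu(u),\qquad\sum_k\nu(\rho_kV)\le\nu(V),\qquad
\sum_k\nu(W\sigma_k)\le4\nu(W).
$$

The first inequality follows from $\|R_k\|\le1+\eps$ and from H\"older's
inequality $\sum_k\|\iota_k^*f\|\,\|\pi_kx\|\le\|f\|\,\|x\|$.

For the second one, let $Z_k'=\sum_{l\le k}(\ker\rho_lV)^\perp$, and let $\Pi_k$
be the orthogonal projection onto $Z_k'\ominus Z_{k-1}'$. By (\ref{four}),
$\|\rho_kV\|\le10\eta_k$. Hence
$$
\rho_kV-\rho_kV\Pi_k=\rho_kVP_{Z'_{k-1}}
$$
has nuclear norm at most $10\,n_{k-1}\eta_k$, and by (\ref{sum}) these numbers
add up to $O(\eps)$. For a term $g\otimes x$ in a representation of $V$, the
Cauchy--Schwarz inequality and (\ref{holder}) give
$\sum_k|\Pi_kg|\,\|\rho_kx\|\le(1+\eps)|g|\,\|x\|$. Thus
$\sum_k\nu(\rho_kV\Pi_k)\le(1+\eps)\nu(V)$.

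The third inequality is proved in the same way for the adjoint operators. One
uses $\|W\sigma_k\|\le3\eta_k$ and the bound
$(\sum_k\|\iota_k^*f\|^2)^{1/2}\le4\|f\|$, which is dual to (\ref{holder}). This
proves the Claim.

\medskip
Apply the induction hypothesis to the operators
$$
T_k=\begin{pmatrix}\rho_ku\sigma_k&\rho_kV\\ W\sigma_k&0\end{pmatrix}
\qquad\mbox{on }X_k\oplus Z' ,
$$
and let $q_k$ be the resulting Euclidean norms. Set
$$
q(x)=2\Big(|Qx|^2+\sum_kq_k(\rho_kx)^2\Big)^{1/2}.
$$
By (\ref{split}) and (\ref{holder}), $4^{-m-1}\|\cdot\|\le q\le4^{m+1}\|\cdot\|$.
Let $\mathcal K$ be the Hilbert sum of $Z'$ and of the spaces $(X_k,q_k)$.
Define $U:X\oplus Z\to\mathcal K$ and $U':\mathcal K\to X\oplus Z$ by
$$
U(x,z)=\big((2Qx,z),(2\rho_kx)_k\big),\qquad
U'\big((e,z),(y_k)_k\big)=\Big(\tfrac12Je+\tfrac12\sum_k\sigma_ky_k,\ z\Big).
$$
Then $U$ is an isometry on $(X,q)\oplus_2Z$ and $U'U=\Id$, so
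$\nu_q(T)\le\nu(UTU')$. Computing the blocks, and regarding each of them as an
operator on $\mathcal K$, we find that
$$
UTU'=T_0+\sum_kT_k+\sum_{k\ne l}\rho_ku\sigma_l .
$$
For $k\ne l$, the operator $\rho_ku\sigma_l$ has rank at most $N_{\min(k,l)}$. By
(\ref{four}), its norm from $(X_l,q_l)$ to $(X_k,q_k)$ is at most
$2\cdot16^m\eta_{\max(k,l)}$. So, by (\ref{sum}), the last sum has trace class
norm $O(\eps)$. The Claim and (\ref{three}) now give
$$
\nu_q(T)\le(a_m+8b_m+4)\,\nu(u)+(2b_m+2)\big(\nu(v)+\nu(w)\big)+O(\eps).
$$
Since $a_{m+1}=a_m+8b_m+24$, $b_{m+1}=2b_m+3$ and $\nu(u)+\nu(v)+\nu(w)=1$, the
induction step is complete once $\eps$ is so small that the term $O(\eps)$ is at
most $1$. \pend

\end{document}
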